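\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newcommand{\proof}{\noindent{\it Proof.\ }}
\newcommand{\eee}{\hfill\rule{1ex}{1ex}\par\medskip}
\newcommand{\ot}{\otimes}
\newcommand{\one}{\mathbf 1}
\newcommand{\C}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\K}{\mathcal K}
\newcommand{\LL}{\mathcal L}
\newcommand{\N}{\mathcal N}
\newcommand{\Z}{\mathcal Z}
\newcommand{\id}{\mathrm{id}}
\newcommand{\lt}{\mathrm{lt}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\Img}{Im}
\DeclareMathOperator{\FP}{FPdim}

\title{\Large\bf Koszul Property and Poincar\'e Series\\ of Matrix Bialgebras of Arbitrary Type}
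\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study the quantum plane and the matrix bialgebra of an arbitrary closed Yang--Baxter operator over an arbitrary field. Their Koszul complexes are proved to be exact in all high degrees, uniformly in the homological degree. Consequently all high Veronese subalgebras are Koszul. It also follows that the homology of the braid groups with coefficients in the tensor powers is finitely presented over the quantum plane in each homological degree, and that its Poincar\'e series is controlled by that of the quantum plane.
\end{abstract}

Since the work of Manin \cite{manin} and of Faddeev, Reshetikhin and Takhtajan \cite{frt}, a Yang--Baxter operator $R$ on a finite dimensional space $V$ has been studied through two quadratic algebras: the quantum plane $S=T(V)/(\Img(R-1))$ and the matrix bialgebra $E$. They replace the polynomial functions on a vector space and on the semigroup of matrices. One wants to know how much of commutative homological algebra survives in them.

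For Hecke operators whose Hecke algebras are semisimple, in characteristic zero, Gurevich \cite{gur} treated the quantum planes. Phung Ho Hai \cite{hai} proved that $E$ is Koszul and computed its Poincar\'e series. Skryabin \cite{skr} extended this to roots of unity under a condition on the Hecke modules which occur. These proofs use the representation theory of Hecke algebras, which has no substitute for general $R$. Nor is the conclusion true in general, since every commutative quadratic algebra is a tensor factor of some $S$. What one can hope for is what holds for commutative algebras: finite regularity, and Backelin's theorem \cite{back} that high Veronese subalgebras are Koszul.

The same question has come up in topology, because $S_n=H_0(B_n,V^{\ot n})$, where $B_n$ is the braid group. Ellenberg, Venkatesh and Westerland \cite{evw} proved homological stability for certain Hurwitz spaces by showing that a complex $V^{\ot p}\ot M$, attached to an $S$-module $M$, is exact in high degrees. For conjugation invariant subsets of finite groups, Ellenberg, Tran and Westerland \cite{etw} bounded the Betti numbers, and Bianchi and Miller \cite{bm} proved finite generation over $S$. Landesman and Levy \cite{ll} proved stability for finite racks. For general $R$ there are the vanishing theorems of Ellenberg and Shusterman \cite{es} and of Ma \cite{ma}, which concern the case $\dim S<\infty$.

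We treat every closed $R$ over every field. This class contains the braidings of all finite dimensional modules over quasitriangular Hopf algebras and of all finite dimensional Yetter--Drinfeld modules. The main result is Theorem \ref{main}: the complex $V^{\ot p}\ot M$ of a finitely generated equivariant $S$-module is exact in all high degrees of $M$, with one bound for all $p$. It has the following consequences.
\begin{enumerate}
\item The Veronese subalgebras $S^{(N)}$ and $E^{(N)}$ are Koszul for all large $N$.
\item For every $q$, the $S$-module $\bigoplus_nH_q(B_n,V^{\ot n})$ is finitely presented.
\item There is a constant $C$ with $\dim H_q(B_n,V^{\ot n})\le C^q\max_{j\le n}\dim S_j$ for all $q,n$.
\item If multiplication by an element of $S$ stabilizes $H_0$, then it stabilizes every $H_q$, in a range linear in $q$.
\end{enumerate}
Our constants are not effective, and we do not treat operators which are not closed.

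In commutative algebra one cuts by hyperplanes, but $S$ need not have normal elements. We produce substitutes by changing the category in which $V$ lives. The change is a degeneration of the function algebra of the quantum group, modelled on Popov's contraction \cite{popov}. Two recent results are important here. The use of a linear relation among the $n!$ permutation braids to obtain duals is due to Etingof and Penneys \cite{ep}. The final step rests on the theorem of Coulembier, Stroi\'nski and Zorman \cite{csz} on exact algebras.

\section{Quadratic algebras and matrix bialgebras}
\subsection{Quadratic algebras}
The assertions above are insensitive to extension of the ground field $k$, so we take $k$ algebraically closed. Let $A=\bigoplus A_n$ be a graded algebra with $A_0=k$, generated by a finite dimensional $A_1$. Write $P_A(t)=\sum\dim A_n\,t^n$ and $A^{(N)}=\bigoplus A_{nN}$. Let $t_i(A)$ be the supremum of the degrees occurring in $\Tor^A_i(k,k)$. Thus $A$ is Koszul if $t_i(A)\le i$ for all $i$. We use the following result of Backelin \cite{back}, see also \cite[Chapter 3]{pp}.

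\begin{lem}\label{backelin}
Let $\nu\ge1$. If $t_i(A)-1\le\nu(i-1)$ for all $i\ge1$, then $A^{(N)}$ is Koszul for all $N\ge\nu$.
\end{lem}

\subsection{Matrix bialgebras}\label{matrix}
A Yang--Baxter operator is an invertible $R\in\End(V\ot V)$ with $R_1R_2R_1=R_2R_1R_2$. Write $R=P\mathsf R$, where $P$ is the flip. Then $R$ is {\it closed} if $\mathsf R$ and $\mathsf R^{-1}$ remain invertible after transposition in the first factor. In this case $V$ is a comodule over a coquasitriangular Hopf algebra, and $R$ is its braiding \cite{hay,sch}.

Put $S(V,R)=T(V)/(\Img(R-1))$. As in \cite{hai}, the matrix bialgebra is
\[E=S(V^*\ot V,\mathcal R),\qquad \mathcal R=P_{23}(R^{*-1}\ot R)P_{23}.\]
Directly from the definition, $\mathcal R$ is closed if $R$ is. So a theorem on all closed quantum planes is also a theorem on matrix bialgebras.

Here is the example mentioned in the introduction. Let $r_1,\dots,r_m\in V_1\ot V_1$, let $V_0$ have the basis $e_1,\dots,e_m$, and let $V=V_0\oplus V_1$. Define $t\in\End(V\ot V)$ by $t(e_i\ot e_j)=\delta_{ij}r_i$, and by $t=0$ on the other three summands. Any product of two of $t_{12},t_{13},t_{23}$ vanishes, and $R=P(1+t)$ is a closed Yang--Baxter operator. Its quantum plane is $\mathrm{Sym}(V_0)\ot\mathrm{Sym}(V_1)/(r_1,\dots,r_m)$.

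\subsection{Tensor categories}\label{cat}
Tensor categories are as in \cite{egno}: rigid, locally finite over an algebraically closed field, and with simple unit. Tensor subcategories are full and closed under subquotients. A subobject of an ind-object is {\it finite} if it has finite length. A tensor category has {\it moderate growth} if for each $Z$ the length of $Z^{\ot n}$ grows at most exponentially. Categories of comodules have this property.

We read a Yang--Baxter operator on $Z\ot Z$ as the left strand passing over the right one. For $w\in\mathfrak S_n$ let $T_w\in\End(Z^{\ot n})$ be the product of the $R_i$ along a reduced expression of $w$. Moderate growth gives $\dim\End(Z^{\ot n})\le\beta^n$ for some $\beta\ge1$. Hence
\begin{equation}\label{dep}
\text{the $T_w$, $w\in\mathfrak S_n$, are linearly dependent for $n\ge3\beta$.}
\end{equation}

A {\it braided pair} $(\D,\LL)$ consists of a tensor category $\D$, a tensor subcategory $\LL$ of moderate growth containing all simple objects, and isomorphisms
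\[c_{M,Y}:M\ot Y\longrightarrow Y\ot M\qquad(M\in\D,\ Y\in\LL),\]
natural and satisfying both hexagon identities. In particular $\LL$ is braided. The model is the pair of representation categories of a parabolic quantum subgroup and of its Levi quotient. A {\it central} object is an $X\in\D$ together with an extension of $c_{X,-}$ to a half-braiding on all of $\D$. It carries the Yang--Baxter operator $R=c_{X,X}$. A braided tensor category $\C$ of moderate growth gives the pair $(\C,\C)$, in which every object is central.

\subsection{The Koszul complex}
Let $X$ be central. An {\it $X$-module} is a sequence of objects $M_m\in\D$, zero for $m\ll0$, with morphisms $\mu:X\ot M_m\to M_{m+1}$ such that
\[\mu(1\ot\mu)(R\ot1)=\mu(1\ot\mu).\]
It is {\it finitely generated} if $M_{m+1}=XM_m$ for $m\gg0$. Following \cite{evw}, put
\[\K_p(M)=X^{\ot p}\ot M,\qquad\partial=\sum_{i=1}^p(-1)^{p-i}(1\ot\mu)R_{p-1}\cdots R_i .\]
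Let $H_p(M)_m$ be the homology at $X^{\ot p}\ot M_m$. We call $M$ {\it regular} if there is $\nu$ such that $H_p(M)_m=0$ for all $m>\nu$ and all $p$.

For $Z\in\D$ the object $Z\ot M$ is an $X$-module, on which $X$ acts after passing over $Z$. The action $\mu:X\ot M\to M$ is then a morphism of $X$-modules of degree one.

\begin{lem}\label{kos}
{\rm(a)} If two terms of a short exact sequence are regular, so is the third.

{\rm(b)} If $M$ is finitely generated and $M/M'$ is regular, then $M'$ is finitely generated.

{\rm(c)} $H(Z\ot M)\cong Z\ot H(M)$ naturally in $Z$, and $\mu$ induces zero on homology.
\end{lem}
\proof Since $H_0(M)=M/XM$, assertions (a) and (b) follow from the exact sequence
\[H_p(M')_m\to H_p(M)_m\to H_p(M/M')_m\to H_{p-1}(M')_{m+1}\to\cdots.\]
Passing $X^{\ot p}$ over $Z$ gives $\K(Z\ot M)\cong Z\ot\K(M)$. The identity map $h:\K_p(X\ot M)\to\K_{p+1}(M)$ satisfies $\partial h+h\partial=\K(\mu)$.\eee

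\section{The triangular form of a Yang--Baxter operator}
The aim of this section is Theorem \ref{triang}, which breaks $X$ into small pieces. In 2.1 we describe base change along a commutative algebra, and in 2.2 we construct the algebra which we need. In 2.3 and 2.4 we show that after this base change every object has a filtration with braided quotients. The process is iterated in 2.5.

\subsection{Modules over a prime algebra}\label{prime}
Let $(\D,\LL)$ be a braided pair and $F$ a commutative algebra in $\Ind\LL$. Assume that $F$ is {\it prime}: it is nonzero, and products of nonzero subobjects are nonzero. A right $F$-module $N$ in $\Ind\D$ is a bimodule, with $F$ acting on the left through $c_{N,F}^{-1}$. The modules thus form a monoidal category, in which the free modules $M\ot F$ are flat.

Call $N$ {\it torsion} if each of its finite subobjects is killed by a nonzero subobject of $F$. Free modules are torsion-free. Torsion modules are closed under subquotients, extensions, sums and tensoring with arbitrary modules. Hence $\Tor^F$ of a torsion module with any module is torsion, and tensoring preserves morphisms with torsion kernel and cokernel.

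The quotient $\D_F$ by the torsion modules is therefore an abelian monoidal category with right exact tensor product, again written $\ot$. The functor $\omega M=M\ot F$ is exact, faithful and monoidal, and the objects $\omega M$ generate $\D_F$. The unit is simple, so $K=\End\one$ is a field. For $M\in\D$ the given isomorphisms $c$ induce isomorphisms
\begin{equation}\label{pass}
\omega M\ot N\longrightarrow N\ot\omega M ,
\end{equation}
defined and natural for $N\in\LL_F$, and for all $N\in\D_F$ if $M$ is central. In particular $\ot$ is $K$-bilinear. The category of $\overline K$-modules in $\D_F$ has the same properties, and the next two lemmas hold in both categories.

An object is {\it dualizable} if it has all iterated left and right duals. Such an object is flat. A subobject $A'\subset A$ is {\it pure} if $A$ and $A/A'$ are dualizable.

\begin{lem}\label{dual}
{\rm(a)} If $G$ is dualizable and $\alpha:\one\to G$ is nonzero, then $\alpha\ot\id_N$ and $\id_N\ot\alpha$ are injective for all $N$.

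{\rm(b)} Let $f$ be a morphism of dualizable objects. Suppose that the kernels of $f$ and of its iterated transposes commute with tensoring on either side. Then $\Ker f$ and $\Coker f$ are dualizable.

{\rm(c)} If $A'\subset A$ is pure, then $A'$ is dualizable, and there are $0\ne\alpha:\one\to\omega G$ and $\Psi:A\to\omega G\ot A'$ with $\Psi|_{A'}=\alpha\ot\id$. Purity is transitive.
\end{lem}
\proof (a) The kernel $N'$ satisfies $\alpha\ot\id_{N'}=0$, hence $\alpha^*\ot\id_{N'}=0$. As $\alpha^*:G^*\to\one$ is onto, $N'=0$. The other side is symmetric.

(b) Let $A$ be the source of $f$. The coevaluation $\one\to A\ot\Coker f^*$ lands in $\Ker(f\ot1)=\Ker f\ot\Coker f^*$. The evaluation descends to $\Coker f^*\ot\Ker f$. These maps inherit the duality identities. Now apply this to all transposes, on both sides.

(c) Let $g:A\to B=A/A'$. Pull back the coevaluation of $B$ along $g\ot1$, and map a free module to the pullback so that its map to $\one$ is nonzero. By transposition we get $\alpha\ne0$ and $s:B\to\omega G\ot A$ with $(1\ot g)s=\alpha\ot\id$. Put $\Psi=\alpha\ot\id-sg$. Dualizing the identity for $s$ shows that all even transposes of $g$ are onto. So the odd ones stay injective after tensoring, and (b) applies to $g$ and its transposes. Thus an inclusion of dualizable objects is pure exactly when its transpose is onto, which gives transitivity.\eee

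A {\it pure subquotient} is a dualizable quotient of a pure subobject. This notion is compatible with sums, tensor products and duals.

\begin{lem}\label{flag}
Let $R$ be a Yang--Baxter operator on $X$, and let $X_1\supsetneq\dots\supsetneq X_{n+1}$ be pure subobjects of $X$, with $Y_i=X_i/X_{i+1}$. Suppose that $R(X\ot X_i)=X_i\ot X$, and that the induced maps $X\ot Y_i\to Y_i\ot X$ carry $X_j\ot Y_i$ onto $Y_i\ot X_j$. Then the $T_w$, $w\in\mathfrak S_n$, are linearly independent.
\end{lem}
\proof Fix $w$. Restrict to the tensor product in which the strand that $T_w$ takes to the place $i$ starts in $X_i$, and project the result to $\bigotimes_iX/X_{i+1}$. In any $T_v$ the strand ending in the first place passes under the others, so it stays in its subobject. Hence $T_v$ gives zero unless this strand starts in $X_1$. If it does, the other strands pass over $Y_1$ and stay in their subobjects. By induction $T_v$ gives zero for $v\ne w$, whereas $T_w$ has the image $Y_1\ot\dots\ot Y_n\ne0$.\eee

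\subsection{A degeneration of the function algebra}\label{degen}
Until the end of 2.4, assume that $\LL$ is generated by nonzero objects $Y_1,\dots,Y_r$, and that the tensor subcategory generated by $W=\bigoplus Y_i\ot Y_i^*$ is not finite. Write $Z\preceq Z'$ if $Z$ is a subquotient of a sum of copies of $Z'$. The objects $Z\preceq Z'$ form a finite category \cite[2.14]{del}. So $W^{\ot n}\preceq W^{\ot m}$ implies $n\le m$.

\begin{lem}\label{val}
There is a real function $\deg$ on the nonzero objects of $\LL$, monotone for $\preceq$, with
\[\deg(Z\oplus Z')=\max(\deg Z,\deg Z'),\quad\deg(Z\ot Z')=\deg Z+\deg Z',\quad\deg W>0.\]
\end{lem}
\proof Let $G=\one\oplus\bigoplus(Y_i\oplus Y_i^*)$ and $v_0(Z)=\min\{m:Z\preceq G^{\ot m}\}$. We first show that $\lambda=\lim v_0(W^{\ot n})/n$ is positive. For $a\in\mathbb Z^r$ let $Y^a=\bigotimes Y_i^{\ot a_i}$, where negative powers mean duals. Let $\LL_a$ consist of the objects $Z\preceq Y^a\ot W^{\ot n}$, $n\ge0$. If $0\ne L\in\LL_a\cap\LL_b$, then $\LL_a=\LL_b$, because $Z\subset Z\ot L^*\ot L$. So the $a$ with $\LL_a=\LL_0$ form a subgroup $\Lambda$, and the other $\LL_a$ have no simple object in common with $\LL_0$.

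If $W^{\ot n}\preceq G^{\ot m}$, it follows that $W^{\ot n}\preceq\bigoplus Y^a\ot W^{\ot m}$, the sum being over $a\in\Lambda$ with $|a|\le m$. Such an $a$ is a sum of $O(m)$ elements of a fixed finite subset of $\Lambda$, whence $Y^a\preceq W^{\ot O(m)}$. Thus $n=O(m)$, and $\lambda>0$.

The rest is the argument of Berkovich \cite[1.2, 1.3]{berk}. Consider the monotone functions $v$ which take $\oplus$ to $\max$, are subadditive for $\ot$, and vanish at $\one$. They satisfy $v(Z)\ge-v(Z^*)$. This class is closed under infima of chains, and under the operations
\[v^\infty(Z)=\lim v(Z^{\ot n})/n,\qquad v_L(Z)=\lim\bigl(v(Z\ot L^{\ot n})-nv(L)\bigr),\]
the second one being applied only when $v=v^\infty$. Neither operation increases $v$. The function $(v_0^\infty)_W$ satisfies $v(Z\ot W)=v(Z)+\lambda$, and this condition is preserved as well. By Zorn's lemma there is a minimal function satisfying it. Then $v=v^\infty=v_L$ for all $L$, so $v$ is additive for $\ot$.\eee

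Give the pair $(\D\boxtimes\LL,\Z)$, $\Z=\LL\boxtimes\LL$, the isomorphisms $c$ in the first factor and the inverse braiding in the second. Write $M_1=M\boxtimes\one$ and $Z_2=\one\boxtimes Z$. Each $Z_2$ is central, and $M_1$ is central if $M$ is.

The tensor product $\Z\to\LL$ is a central functor. So the value $O\in\Ind\Z$ of its right adjoint at $\one$ is a commutative algebra, by the formal argument of \cite[Lemma 3.5]{dmno}. It plays the role of the function algebra. Since $Z_1$ and $Z_2$ have the same image in $\LL$, there is an isomorphism of $O$-modules
\begin{equation}\label{phi}
Z_1\ot O\cong Z_2\ot O\qquad(Z\in\LL).
\end{equation}
Let $C(Z)$ be the image of the morphism $Z^*\boxtimes Z\to O$ adjoint to the evaluation. Then $C(Z)C(Z')=C(Z\ot Z')$. The coefficients of (\ref{phi}) span $C(Z^*)$, and those of its inverse span $C(Z)$. If the abelian category $\LL$ is written as the category of finite dimensional comodules over a coalgebra, then $O$ is the regular bicomodule and $C(Z)$ is the coefficient coalgebra of $Z$. So every finite subobject of $O$ is some $C(Z)$, and $C(Z)\subset C(Z')$ means $Z\preceq Z'$.

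Let $O_{\le a}$ be the sum of the $C(Z)$ with $\deg Z\le a$, and put
\[F=\bigoplus_{a\in\mathbb R}O_{\le a}/O_{<a},\qquad\E=(\D\boxtimes\LL)_F .\]
The algebra $F$ is prime because $\deg$ is additive. We denote the images of $M_1$ and $Z_2$ in $\E$ by the same letters. Let $\overline\E$ be the category of $\overline K$-modules in $\E$.

\subsection{Cramer's rule}\label{cramer}
This subsection applies to both $\E$ and $\overline\E$. Subquotients of the $M_1$ are said to be of the {\it first kind}, and subquotients of the $Z_2$ of the {\it second kind}.

The flip $\tau:M_1\ot Z_2\to Z_2\ot M_1$ equals both $c_{M_1,Z_2}$ and $c_{Z_2,M_1}^{-1}$. By (\ref{pass}) it carries $M_1\ot B$ onto $B\ot M_1$, and $A\ot Z_2$ onto $Z_2\ot A$, for all subobjects $A\subset M_1$ and $B\subset Z_2$. If $A$ or $B$ is pure, then $A\ot B=(M_1\ot B)\cap(A\ot Z_2)$. Hence $\tau$ induces isomorphisms
\[\tau:N_1\ot N_2\longrightarrow N_2\ot N_1\]
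for $N_1$ of the first and $N_2$ of the second kind, provided one of them is pure. They satisfy the hexagon identities. They are natural in each variable as long as the other one is pure, as one sees by applying the above to the graph of a morphism.

\begin{lem}\label{cr}
Let $Z,Z'\in\LL$, and let $N_1$, $N_2$ be pure subquotients of $Z_1$, $Z'_2$ respectively. Then the kernel, image and cokernel of any $f:N_1\to N_2$ are dualizable.
\end{lem}
\proof We may assume $f\ne0$. Let $j:I\to N_2$ be the image of $f$, and let $I^{(n)}\subset N_2^{\ot n}$ be the image of $f^{\ot n}$. These objects are of both kinds. By naturality,
\[\tau_{I,N_2}(f\ot j)=(j\ot f)\tau_{N_1,I}.\]
So $\tau_{I,N_2}$ restricts to an automorphism $\sigma$ of $I^{(2)}$, and we get automorphisms $\sigma_1,\dots,\sigma_{n-1}$ of $I^{(n)}$. They satisfy the braid relations, because $\tau_{N_1,I^{(2)}}$ is natural with respect to $\sigma$.

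The $T_w(\sigma)$ are linearly dependent for large $n$. To see this, write $I=B/B'$ with $B'$ pure in $Z'_2$, and let $\pi:Z_2'\to Z_2'/B'$ be the projection. The inverse of (\ref{pass}) is a map $N\ot Z'_2\to Z'_2\ot N$, natural in $N$. It is $R=c_{Z',Z'}$ for $N=Z'_2$, and it is $\tau$ for $N=I$. Write $T_w$ as $1\ot T_{w'}$ followed by the passage of the first strand over some of the others. Induction on $n$ gives $\pi^{\ot n}T_w(R)=T_w(\sigma)\pi^{\ot n}$ on $B^{\ot n}$. Now use (\ref{dep}).

Take the least $n$ for which there is a relation. Then $n\ge2$, and the relation has the form
\[\sum_{l\le i}t_l(\alpha_l\ot1)=0,\qquad t_l=\sigma_l\cdots\sigma_{n-1},\quad\alpha_l\in\End I^{(n-1)} .\]
By minimality we may assume $\alpha_i\ne0$. Thus on $I^{(n)}$
\begin{equation}\label{rel}
\alpha_i\ot1=-\sum_{l<i}t_i^{-1}t_l(\alpha_l\ot1).
\end{equation}
For $l<i$, the map $t_l$ is a restriction of
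\[1\ot\tau:N_2^{\ot l-1}\ot I^{(n-l)}\ot N_2\longrightarrow N_2^{\ot l}\ot I^{(n-l)} .\]
The operator $t_i^{-1}$ acts on the factor $I^{(n-l)}$ of the target. So the right side of (\ref{rel}) extends to a morphism $I^{(n-1)}\ot N_2\to N_2^{\ot n-1}\ot I$. Compose it with $f^{\ot n-1}\ot1$, and move $N_1^{\ot n-1}$ to the target by duality. We obtain a dualizable $G$, a nonzero $\alpha:\one\to G$, and $\Psi:N_2\to G\ot I$ with $\Psi j=\alpha\ot\id_I$.

By Lemma \ref{dual}(a), $j\ot\id_N$ is injective for every $N$. Hence $I\ot-$ is exact, and $\Ker(f\ot\id_N)=\Ker f\ot N$. The mirror image of the argument, with $\tau^{-1}$ and $\sigma^{-1}$, gives the same for $\id_N\ot f$. The two factors of $\Z$ play symmetric roles, so all this applies to the iterated transposes of $f$. Lemma \ref{dual}(b),(c) finishes the proof.\eee

\subsection{Elementary divisors}
Call an object {\it two-sided} if it is a pure subquotient both of some $Z_1$ and of some $Z_2'$, with $Z,Z'\in\LL$. By 2.3, Lemma \ref{flag} applies to every chain of pure subobjects of $Z_1$ with two-sided quotients. So by (\ref{dep}) the lengths of such chains are bounded.

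\begin{pro}\label{smith}
For $0\ne Z\in\LL$, the object $Z_1\in\E$ has a finite filtration by pure subobjects with two-sided quotients. If $\deg Z+\deg Z^*>0$, then at least two quotients are nonzero.
\end{pro}
\proof Let $\Gamma$ be the module (\ref{phi}). It has two filtrations $\Gamma^i_a=Z_i\ot O_{\le a}$, with graded modules $Z_i\ot F$. A nonzero finite subobject $U\subset\Gamma$ has two degrees $\deg_iU$ and two leading terms $\lt_iU\subset Z_i\ot F$. Put $\delta(U)=\deg_1U-\deg_2U$. Then
\begin{equation}\label{range}
-\deg Z^*\le\delta(U)\le\deg Z,
\end{equation}
and the bounds are attained at $U=Z_1$ and $U=Z_2$. We use the same notation for subobjects of $G\ot\Gamma$, $G\in\Z$. Define graded submodules
\[A_a=\sum_{\delta(U)\ge a}\lt_1U,\qquad B_a=\sum_{\delta(U)\le a}\lt_2U,\]
and define $A_{>a}$, $B_{<a}$ by strict inequalities. The Zassenhaus lemma gives
\begin{equation}\label{zass}
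A_a/A_{>a}\cong B_a/B_{<a}.
\end{equation}
We must show that in $\E$ these filtrations have finitely many steps, and that the steps are given by (\ref{zass}). The following approximation argument excludes a step at a limit which is not attained.

\medskip\noindent{\it Claim. Let $b<a$. If in $\E$ the subobject $B_b$ is pure and $B_s=B_b$ for $b\le s<a$, then $A_s=A_a$ in $\E$ for $s$ slightly less than $a$.}\medskip

Take $\alpha:\one\to G$ and $\Psi:Z_2\to G\ot B_b$ from Lemma \ref{dual}(c), with $G\in\Z$. The morphism $\Psi$ is represented by a module map on $Z_2\ot J$, for a nonzero ideal $J$. Tensoring $\alpha$ and $\Psi$ with the transpose of a nonzero finite subobject of $J$, we make both of them module maps. Passing to components, we make them homogeneous of the same degree $e$. After embedding $G$ into a larger object, they lift to maps of $O$-modules $\tilde\alpha:O\to G\ot O$ and $\rho:\Gamma\to G\ot\Gamma$ with
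\[\tilde\alpha(\one)\subset G\ot O_{\le e},\qquad\rho(Z_2)\subset G\ot(\Gamma^2_e\cap\Gamma^1_{e+b}).\]
Put $\Theta=\tilde\alpha\ot\id_\Gamma-\rho$. Then
\begin{equation}\label{theta}
(1\ot\Theta-\tilde\alpha\ot1)\Theta=-(1\ot\Theta)\rho .
\end{equation}
For the second filtration, $\Theta$ induces $\alpha\ot\id-\Psi$, which kills $B_b$. Hence the right side of (\ref{theta}) raises $\deg_2$ by at most $2e-\varepsilon$, for some $\varepsilon>0$.

Let $\delta(U)>\max(b,a-\varepsilon)$ and $U'=\Theta U$. Since $\deg_1\rho U\le\deg_2U+e+b<\deg_1U+e$, we have
\[\deg_1U'=\deg_1U+e,\qquad\lt_1U'=(\alpha\ot\id)\lt_1U .\]
Suppose that $\delta(U')<a$. Then $\lt_2U'$ lies in $G\ot B_b$ up to torsion. On it the first factor in (\ref{theta}) induces $-\alpha\ot1$, which is injective. So (\ref{theta}) gives $\deg_2U'\le\deg_2U+e-\varepsilon$. This means $\delta(U')\ge\delta(U)+\varepsilon>a$, a contradiction. Thus $\delta(U')\ge a$ and $(\alpha\ot\id)\lt_1U\subset G\ot A_a$. By Lemma \ref{dual}(a), $\lt_1U$ lies in $A_a$ up to torsion. The claim is proved.

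Exchanging the two filtrations gives a second claim: if $b>a$, $A_b$ is pure and $A_s=A_b$ for $a<s\le b$, then $B_s=B_a$ for $s$ slightly greater than $a$.

From now on we work in $\E$. Call $a$ {\it tame} if $A_a,A_{>a},B_{<a},B_a$ are pure, and if $(A_s,B_s)$ equals $(A_a,B_{<a})$ for $s$ slightly less than $a$ and $(A_{>a},B_a)$ for $s$ slightly greater than $a$. The tame numbers form an open set which contains all $a\ll0$. Suppose that $a$ is the least number which is not tame.

By (\ref{zass}) the steps below $a$ are two-sided, so there are finitely many of them. Thus $A_s$ and $B_s$ are constant and pure on an interval $[b,a)$. By the claim, $A_a$ is this constant value of $A_s$. Lemma \ref{cr}, applied to the morphism $A_a\to Z_2/B_{<a}$ given by (\ref{zass}), shows that $A_{>a}$ and $B_a$ are pure. Since $\one$ is simple, the coevaluation of $A_{>a}$ factors through $A_s\ot A_{>a}^*$ for some $s>a$. Then $A_s=A_{>a}$. Now the second claim shows that $a$ is tame, a contradiction.

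So all numbers are tame, and the $A_a$ form the required filtration. As the bounds in (\ref{range}) are attained, there are steps at $-\deg Z^*$ and at $\deg Z$.\eee

\subsection{The triangular form}
\begin{thm}\label{triang}
Let $\C$ be a braided tensor category of moderate growth, generated by $X$. There are a braided pair $(\D,\LL)$ over an extension field, a central object $X'\in\D$, and an exact faithful monoidal functor $\C\to\D$ taking $(X,c_{X,X})$ to $(X',c_{X',X'})$, such that $Y\ot Y^*$ generates a finite tensor category for every composition factor $Y$ of $X'$.
\end{thm}
\proof Consider all data with these properties except possibly the last one; $(\C,\C,X)$ is an example. By Lemma \ref{flag} (with $F=\one$) and (\ref{dep}), the length of $X'$ is bounded in terms of $X$. Choose data for which it is maximal. We may assume that $\D$ is generated by $X'$, and $\LL$ by its composition factors $Y_i$. Suppose that the last property fails. Then 2.2--2.4 apply.

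Let $\LL'\subset\overline\E$ be the full subcategory of two-sided objects. It is closed under sums, tensor products and duals, and by Lemma \ref{cr} under kernels and cokernels. If $Q\in\LL'$ is a pure subquotient of $Z_1$ and $\dim\End Z^{\ot n}\le\beta^n$, then $Q^{\ot m}$ has length at most $3\beta^m$, by Lemma \ref{flag} and (\ref{dep}). So $\LL'$ is a tensor category of moderate growth over $\overline K$.

The simple objects of $\LL'$ have only scalar endomorphisms and no nonzero maps to each other. By \cite[1.2]{ringel}, the objects of $\overline\E$ with a finite filtration by them form an exact abelian subcategory, with the same simple objects. Let $\D'$ consist of those objects of this subcategory which are pure subquotients of some $M_1$, $M\in\D$. By Lemma \ref{dual}(c) it is closed under subquotients in this subcategory. So $\D'$ is a tensor category, and with the isomorphisms $\tau$ we get a braided pair $(\D',\LL')$.

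The composition factors of any $M\in\D$ lie in $\LL$, so $M_1\in\D'$ by Proposition \ref{smith}. The functor $M\mapsto M_1$ is exact, faithful and monoidal. By (\ref{pass}) the object $X'_1$ is central, with the same Yang--Baxter operator. Since $\deg W>0$, we have $\deg Y_i+\deg Y_i^*>0$ for some $i$, and then $(Y_i)_1$ is not simple. Thus $X'_1$ is longer than $X'$, a contradiction.\eee

\section{Matrix bialgebras of arbitrary type}
In 3.1 we find a substitute for a regular element in the algebras generated by the pieces $Y$. In 3.2 we use it to prove the regularity theorem. The Koszul property is derived in 3.3, and the results on braid groups and Poincar\'e series in 3.4.

\subsection{Regular elements}
Let $Y$ be a nonzero object of a braided tensor category of moderate growth over $k$, such that $Y\ot Y^*$ generates a finite tensor category. Place $Y$ in degree one. It generates a braided tensor category of graded objects $\widetilde\LL=\bigoplus_{n\in\mathbb Z}\LL_n$, with $\LL_0$ finite. Let $D\in\Ind\widetilde\LL$ be a prime quotient of the commutative algebra $T(Y)/(\Img(c_{Y,Y}-1))$, with $D_1\ne0$.

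\begin{pro}\label{elem}
There are nonzero homogeneous $Q,Q'\in\widetilde\LL$ and a morphism $x:Q'\to Q\ot D_e$, $e>0$, which induces an isomorphism $\omega Q'\to\omega Q$ in $\widetilde\LL_D$.
\end{pro}
\proof Let $P$ be a projective generator of $\LL_0$. Choose a simple $L_n\in\LL_n$ for each $n$. Then $Q_n=P\ot L_n$ is a projective generator of $\LL_n$. We proceed in four steps.

{\it Step 1. There is $r$ with $\dim_K\Hom(\omega Q_m,\omega Q_n)<r$ for all $m,n$.} Let $L$ be simple and $a=\dim\Hom(P,L\ot L^*)$. Then $P\ot L$ maps onto $L^{\oplus a}$. Tensoring with $L^*$ and taking Frobenius--Perron dimensions in $\LL_0$, we get $a\le\FP P$. So $\FP(L\ot L^*)$ is bounded. Hence for $Z=Q_n\ot Q_m^*$ we have
\[\dim\End Z^{\ot r}\le\FP(Z\ot Z^*)^r\le\beta^r,\]
with $\beta$ independent of $m,n$. If $e_1,\dots,e_r:\one\to\omega Z$ are independent over $K$, then so are their tensor products in all orders. The $T_w$ permute these products, by (\ref{pass}). By (\ref{dep}) this is impossible for $r\ge3\beta$.

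{\it Step 2. Each $\omega Q_n$ has length less than $r$.} A nonzero torsion-free $D$-module is nonzero in all large degrees. So a finite strictly increasing chain of subobjects of $\omega Q_n$ remains strict under $\Hom(\omega Q_m,-)$ for $m\gg0$, and Step 1 applies. It follows that every $\omega Z$ has finite length. If $N$ is a subquotient of such an object, then $\Hom(\omega Z,N)=\Hom(\one,N\ot\omega Z^*)$ is finite dimensional over $K$, since $\one$ is simple. Hence so are the spaces of morphisms between such subquotients.

{\it Step 3. Infinitely many $\omega Q_n$, $n\ge0$, are isomorphic.} Let $\N$ be the category of subquotients of finite sums of copies of $\omega P$. It is finite over $K$, by Step 2 and \cite[2.14]{del}. It contains $\omega Z$ for $Z\in\LL_n$, $n\ge0$, because $\one\subset\omega D_n^*$ and $Z\ot D_n^*\in\LL_0$. Being a finite module category over $\LL_0\ot_kK$, it is the category of modules over an algebra $A$ in that category \cite[7.10]{egno}.

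A nilpotent ideal of $A$ kills the simple module $\one$. So it kills $P\ot\one$ and all subquotients of its multiples, and therefore it is zero. By the main theorem of \cite{csz}, which holds over any field, an algebra without nonzero nilpotent ideals in a finite tensor category is exact. This means that $P\ot N$ is projective for every $A$-module $N$. So the $\omega Q_n=P\ot\omega L_n$ are projective objects of $\N$ of bounded length. There are only finitely many such objects up to isomorphism.

{\it Step 4. For $e\gg0$ and every projective $Q\in\LL_e$, the space $\Hom(\omega Q,\one)$ is spanned over $K$ by $\Hom(Q,D_e)$.} Take a basis $h_j$ of $\Hom(\omega P,\one)$. Its elements are represented by module maps $P\ot J\to D$, for one nonzero ideal $J$. For $e\gg0$ we have $J_e\ne0$, and the multiplication $\mu:\omega J_e\to\one$ is onto. As $\omega Q$ is projective in $\N$, every $h:\omega Q\to\one$ has the form $\mu h'$.

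The object $J_e^*\ot Q$ is a summand of a sum of copies of $P$. So by duality $h'$ is a $K$-linear combination of maps $(1\ot h_j)\omega f$ with $f:Q\to J_e\ot P$. Finally $\mu(1\ot h_j)=h_j(\mu\ot1)$ comes from a morphism $J_e\ot P\to D$, because $\mu\ot1$ takes $J_e\ot P$ into $P\ot J$.

Now choose $Q=Q_n$ and $Q'=Q_{n+e}$ with isomorphic images and with $e$ large. By Step 4, applied to $Q^*\ot Q'$, the space $\Hom(\omega Q',\omega Q)$ is spanned over $K$ by the $k$-space $\Hom(Q',Q\ot D_e)$. The latter is Zariski dense, since $k$ is infinite. So it meets the nonempty open set of isomorphisms.\eee

\subsection{The regularity theorem}
\begin{thm}\label{main}
Let $X$ generate a braided tensor category of moderate growth. Then every finitely generated $X$-module is regular.
\end{thm}
\proof An exact faithful monoidal functor reflects regularity. So we may work in the pair $(\D,\LL)$ of Theorem \ref{triang}, and we write $X$ for $X'$. Let $0=X_0\subset\dots\subset X_r=X$ be a composition series. We show by descending induction on $i$ that the finitely generated modules killed by $X_i$ are regular. For $i=r$ such a module vanishes in high degrees. Assume the assertion for $i\ge1$. For the rest of the proof, all modules are killed by $X_{i-1}$.

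Let $Y=X_i/X_{i-1}$. The action gives a morphism of modules $Y\ot M\to M$, and $R$ induces $c_{Y,Y}$ on $Y\ot Y$. So the commutative algebra $\widetilde D=T(Y)/(\Img(c_{Y,Y}-1))$ acts on $M$. For each homogeneous $U\subset\widetilde D$ the action $U\ot M\to M$ is a morphism of modules. If $U$ has positive degree, this morphism is zero on homology, by Lemma \ref{kos}(c).

Call a graded ideal $I\subset\widetilde D$ {\it bad} if it kills some finitely generated module which is not regular. Suppose that $0$ is bad. The union $I$ of a chain of bad ideals $I_\lambda$ is bad. Indeed, let $A$ be the quotient of $T(X)/(\Img(R-1))$ by the submodule generated by the action of $X_{i-1}$. If $I$ were not bad, $A/IA$ would be regular. By Lemma \ref{kos}(b) $IA$ would be finitely generated, hence equal to some $I_\lambda A$. But every module is a quotient of a sum of modules $A\ot Z$, with $X$ acting on $A$. So a module killed by $I_\lambda$ would be killed by $I$, and $I$ would be bad after all.

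Let $I$ be a maximal bad ideal and $D=\widetilde D/I$. Let $M$ be finitely generated, killed by $I$ and not regular. By the induction hypothesis $D_1\ne0$. By maximality,
\begin{equation}\label{max}
\begin{minipage}{0.8\textwidth}
a finitely generated module which is killed by $I$ and by a nonzero homogeneous subobject of $D$ is regular.
\end{minipage}
\end{equation}
If $UU'=0$ for two nonzero homogeneous subobjects of $D$, then (\ref{max}) applies to $U'M$ and to $M/U'M$, and $M$ is regular. So $D$ is prime.

Let $M'\subset M$ be the torsion part for $D$. It is an $X$-submodule, since $UXN=XUN$ for subobjects $U\subset D$ and $N\subset M$. Put $M''=M/M'$. The morphism $x$ of Proposition \ref{elem} gives a morphism of $X$-modules
\[x'':Q'\ot M''\longrightarrow Q\ot D_e\ot M''\longrightarrow Q\ot M'' .\]
By 2.1, applied to graded objects, its kernel is torsion, and hence zero. We have $Q\ot U\subset x(Q')D$ for some nonzero homogeneous $U\subset D$. So $\Coker x''$ is killed by $U$, and it is regular by (\ref{max}). Since $e>0$, the morphism $x''$ is zero on homology. Therefore
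\[Q\ot H_p(M'')_m\subset H_p(\Coker x'')_m\qquad\text{for all }p,m,\]
and $M''$ is regular.

By Lemma \ref{kos}(b) the module $M'$ is now finitely generated. As $D$ is prime, one nonzero homogeneous subobject kills all of $M'$. So $M'$ is regular by (\ref{max}). Then $M$ is regular, a contradiction.\eee

\subsection{The Koszul property}
We return to a closed Yang--Baxter operator $R$ on a vector space $V$ of dimension $d$. By 1.2, Theorem \ref{main} applies to the category of comodules generated by $V$, and to the module $S=S(V,R)$. Fix $\nu\ge1$ such that $H_p(S)_m=0$ for $m>\nu$. The definition of $S$ gives $H_0(S)=k$ and $H_1(S)=0$.

\begin{thm}\label{koszul}
Let $R$ be a closed Yang--Baxter operator over any field. Then
\[t_i(S)\le i+(\nu-1)\lfloor i/2\rfloor\qquad(i\ge0),\]
and $S^{(N)}$ is Koszul for all $N\ge\nu$. The same holds for the matrix bialgebra $E$, with the constant $\nu$ of $\mathcal R$.
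\end{thm}
\proof $\K(S)$ is a complex of free right $S$-modules, and $\K(S)\ot_Sk$ has zero differential. So there is a spectral sequence
\[\Tor^S_a(H_p(S),k)\Longrightarrow V^{\ot a+p},\]
in which $V^{\ot i}$ has degree $i$. The module $H_p(S)$ is finite dimensional and lies in degrees at most $p+\nu$. So $\Tor_a^S(H_p(S),k)$ lies in degrees at most $t_a+p+\nu$. The differentials leaving $\Tor_i^S(k,k)$ end in subquotients of $\Tor^S_{i-p-1}(H_p(S),k)$, $p\ge1$. Hence
\[t_i\le\max\Bigl(i,\ \max_{1\le p<i}(t_{i-p-1}+p+\nu)\Bigr),\]
and the bound follows by induction. It gives $t_i-1\le\nu(i-1)$ for $i\ge1$, so Lemma \ref{backelin} applies. Finally, $E$ is the quantum plane of the closed operator $\mathcal R$.\eee

\subsection{The Poincar\'e series}
Put $\mathcal H_q=\bigoplus_nH_q(B_n,V^{\ot n})$. Juxtaposition of braids makes it a module over $\mathcal H_0=S$.

Let $\mathfrak T$ be the tensor algebra of $V$, regarded as a braided Hopf algebra for the braiding $-R$, with $V$ primitive. Let $\Omega$ be the cobar construction of the coalgebra $\mathfrak T$. It is the free algebra on the spaces $V^{\ot n}$, $n\ge1$, placed in weight $n$ and homological degree $n-1$. By \cite[Theorem 1.3 and Section 4]{etw}, $H_q(\Omega)\cong\mathcal H_q$, compatibly with the products.

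For a right differential graded $\Omega$-module $N$ and a left one $N'$, let $N*N'=N\ot\mathfrak T\ot N'$ be the twisted tensor product. It is exact in each variable and computes the derived tensor product over $\Omega$. In particular $N*\Omega\simeq N$ and $\Omega*N'\simeq N'$. The component $V^{\ot p}\to V^{\ot p-1}\ot V$ of the coproduct is $\sum(-1)^{p-i}R_{p-1}\cdots R_i$. So for an $S$-module $M$ we have $k*M\cong\K(M)$.

\begin{thm}\label{fg}
Let $R$ be a closed Yang--Baxter operator over any field. For every $q$ the $S$-module $\mathcal H_q$ is regular, and in particular finitely presented.
\end{thm}
\proof The differential and the product of $\Omega$ are built from $R$, so $\mathcal H_q$ is a module in the category of comodules generated by $V$. Filtering $k*\Omega\simeq k$ by the degree in $\mathfrak T$, we get a spectral sequence $H_p(\mathcal H_q)\Rightarrow k$.

Let $q>0$, and assume that $\mathcal H_0,\dots,\mathcal H_{q-1}$ are regular. The term $H_0(\mathcal H_q)=\mathcal H_q/V\mathcal H_q$ is exhausted by differentials coming from $H_r(\mathcal H_{q-r+1})$, $2\le r\le q+1$. These spaces are finite dimensional. So $\mathcal H_q$ is finitely generated, and it is regular by Theorem \ref{main}. It is finitely presented because $H_1(M)=\Tor_1^S(k,M)$.\eee

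For a complex $N$ with a weight grading put $P(N)=\sum\dim H_q(N)_n\,u^qt^n$. All complexes below are nonnegatively graded and finite dimensional in each weight. Inequalities of series are meant coefficientwise. Let
\[\Phi(u,t)=\sum_{p\ge2}\ \sum_{m\le\nu}\dim H_p(S)_m\,u^{p-1}t^{p+m}.\]
The first part of the next theorem extends to all closed $R$ the kind of estimate obtained in \cite{etw} for conjugacy classes. The second part is the corresponding extension of the stability argument of \cite{evw}.

\begin{thm}\label{series}
Let $R$ be a closed Yang--Baxter operator over any field.

{\rm(a)} We have
\[\sum_{q,n}\dim H_q(B_n,V^{\ot n})\,u^qt^n\le\frac{P_S(t)}{1-\Phi(u,t)} .\]
In particular, with $C=2d^2(\dim S_0+\dots+\dim S_\nu)$,
\[\dim H_q(B_n,V^{\ot n})\le C^q\max\{\dim S_j:\ n-(\nu+2)q\le j\le n\}.\]

{\rm(b)} Let $U\in S_e$, and suppose that left multiplication $U:S_{n-e}\to S_n$ is bijective for $n>n_0$. Then
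\[U:H_q(B_{n-e},V^{\ot n-e})\longrightarrow H_q(B_n,V^{\ot n})\]
is bijective for $n>n_0+(\nu+2)(q+1)$.
\end{thm}
\proof Filtering $N$ by weight shows that $P(N*N')\le P(N)P(k*N')$. Let $I$ be the kernel of $\Omega\to S$. From $k*\Omega\simeq k$ and $k*S\cong\K(S)$ we get $P(k*I)=\Phi$. Put $I_0=\Omega$ and $I_{j+1}=I*I_j$. Then $P(k*I_j)\le\Phi^j$. For every right module $N$, the exact sequence
\[0\to N*I_{j+1}\to(N*\Omega)*I_j\to(N*S)*I_j\to0\]
gives $P(N*I_j)\le P(N*I_{j+1})+P(N*S)\Phi^j$. Moreover $P(N*I_j)\le P(N)\Phi^j$, which is divisible by $u^j$. Therefore
\begin{equation}\label{ineq}
P(N)\le P(N*S)/(1-\Phi).
\end{equation}

The coefficient of $u^{p-1}$ in $\Phi$ is a polynomial in $t$ of degree at most $p+\nu\le(\nu+2)(p-1)$. Its value at $t=1$ is at most $(C/2)^{p-1}$. So the coefficient of $u^q$ in $1/(1-\Phi)$ has degree at most $(\nu+2)q$, and its value at $t=1$ is at most $C^q$. Taking $N=\Omega$ in (\ref{ineq}) gives (a).

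For (b), lift $U$ to $V^{\ot e}\subset\Omega$, in homological degree zero. Let $N$ be the cone of left multiplication by this cycle on $\Omega$. Then $N*S$ is quasi-isomorphic to the cone of $U$ on $S$, whose homology has weights at most $n_0$. By (\ref{ineq}), $H_q(N)_n=0$ for $n>n_0+(\nu+2)q$. The long exact sequence of the cone gives (b).\eee

\begin{thebibliography}{99}\small
\bibitem{back} J. Backelin, On the rates of growth of the homologies of Veronese subrings, Lecture Notes in Math. 1183 (1986), 79--100.
\bibitem{berk} V. Berkovich, {\it Spectral Theory and Analytic Geometry over Non-Archimedean Fields}, AMS, 1990.
\bibitem{bm} A. Bianchi, J. Miller, Polynomial stability of the homology of Hurwitz spaces, arXiv:2303.11194.
\bibitem{csz} K. Coulembier, M. Stroi\'nski, T. Zorman, Simple algebras and exact module categories, arXiv:2501.06629.
\bibitem{dmno} A. Davydov, M. M\"uger, D. Nikshych, V. Ostrik, The Witt group of non-degenerate braided fusion categories, J. Reine Angew. Math. 677 (2013), 135--177.
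\bibitem{del} P. Deligne, Cat\'egories tannakiennes, {\it The Grothendieck Festschrift II}, Birkh\"auser, 1990, 111--195.
\bibitem{es} J. Ellenberg, M. Shusterman, Averages of arithmetic functions over conductors of function fields, arXiv:2601.01242.
\bibitem{etw} J. Ellenberg, T. Tran, C. Westerland, Fox--Neuwirth--Fuks cells, quantum shuffle algebras, and Malle's conjecture for function fields, arXiv:1701.04541.
\bibitem{evw} J. Ellenberg, A. Venkatesh, C. Westerland, Homological stability for Hurwitz spaces and the Cohen--Lenstra conjecture over function fields, Ann. of Math. 183 (2016), 729--786.
\bibitem{egno} P. Etingof, S. Gelaki, D. Nikshych, V. Ostrik, {\it Tensor Categories}, AMS, 2015.
\bibitem{ep} P. Etingof, D. Penneys, Rigidity of non-negligible objects of moderate growth in braided categories, arXiv:2412.17681.
\bibitem{frt} L. Faddeev, N. Reshetikhin, L. Takhtajan, Quantization of Lie groups and Lie algebras, Leningrad Math. J. 1 (1990), 193--225.
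\bibitem{gur} D. Gurevich, Algebraic aspects of the quantum Yang--Baxter equation, Leningrad Math. J. 2 (1991), 801--828.
\bibitem{hai} Phung Ho Hai, Koszul property and Poincar\'e series of matrix bialgebras of type $A_n$, J. Algebra 192 (1997), 734--748.
\bibitem{hay} T. Hayashi, Quantum groups and quantum determinants, J. Algebra 152 (1992), 146--165.
\bibitem{ll} A. Landesman, I. Levy, Homological stability for Hurwitz spaces and applications, arXiv:2503.03861.
\bibitem{ma} Z. Y. Ma, Optimal homological vanishing: cancellation of character sums and Patterson's conjecture over $\mathbb F_q[t]$, arXiv:2606.26440.
\bibitem{manin} Yu. Manin, {\it Quantum Groups and Non-Commutative Geometry}, CRM, Montr\'eal, 1988.
\bibitem{pp} A. Polishchuk, L. Positselski, {\it Quadratic Algebras}, AMS, 2005.
\bibitem{popov} V. Popov, Contraction of the actions of reductive algebraic groups, Math. USSR Sbornik 58 (1987), 311--335.
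\bibitem{ringel} C. M. Ringel, Representations of $K$-species and bimodules, J. Algebra 41 (1976), 269--302.
\bibitem{sch} P. Schauenburg, {\it On Coquasitriangular Hopf Algebras and the Quantum Yang--Baxter Equation}, Algebra Berichte 67, Munich, 1992.
\bibitem{skr} S. Skryabin, On the graded algebras associated with Hecke symmetries, arXiv:1903.06363.
\end{thebibliography}
\end{document}
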